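# Linear differential equations can be solved in time polylogarithmic in their frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A(t)$ be a $d\times d$ analytic matrix function of norm at most $K$. We prove that $[0,1]$ splits into $\operatorname{poly}(d,\log K)$ intervals, on each of which $y'=Ay$ has an exact fundamental matrix $Ve^{\Theta}$, with $\Theta$ diagonal and with $V,V^{-1},\Theta$ slowly varying. Nothing is assumed about eigenvalues, turning points or normality. A zero-error randomized algorithm computes such a representation with backward error $\varepsilon$ in expected time $\operatorname{poly}(d,\log K,\log(1/\varepsilon))$. Consequently, well-conditioned linear initial and boundary value problems with polynomial coefficients are solvable in expected time polynomial in their bit size, however oscillatory or stiff they are.

## 1. Introduction

Standard methods for

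$$y'(t)=A(t)y(t),\qquad 0\le t\le1,\quad y(t)\in\mathbb C^d,\tag{1}$$

have a worst-case cost that grows like a power of $K=\sup\|A\|$. This is exponential in the number of digits of the coefficients. We ask whether a single method can solve all analytic systems (1) at a cost polynomial in $\log K$.

### Previous results

*General bounds.* For a fixed equation with polynomial coefficients, solutions can be evaluated in time quasi-linear in the precision; see van der Hoeven [1]. Bounds that are uniform in the equation, such as those of Pouly and Graça [2], are polynomial in the magnitude of the coefficients rather than in its logarithm.

*Second-order equations.* For $y''+\omega^2qy=0$ with suitably regular $q>0$, Bremer and Rokhlin [3] constructed nonoscillatory phase functions with error exponentially small in $\omega$. Agocs and Barnett [4] proved residual bounds for a phase function solver in the oscillatory regime. Chow and Bremer [5] proved existence and convergence results at a simple turning point for large $\omega$. They left the analysis of higher-order turning points open.

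*Systems.* Classical turning point theory [6] treats a fixed family as a parameter tends to infinity. Adiabatic integrators [7] treat Schrödinger equations, with error bounds depending on eigenvalue separation. The most general frequency-independent solvers we know are those of Aubry and Bremer [8] and Hu and Bremer [9], whose running times are demonstrated experimentally. Hu and Bremer assume distinct eigenvalues away from finitely many points, and report that accuracy deteriorates as $d$ grows. They describe their work as a step toward robust frequency-independent solvers for systems.

To our knowledge, no bound polylogarithmic in $K$ was known for general systems, even for fixed $d$. One obstacle is that the eigenvalues of $A$ need not reveal the frequencies. For example,

$$A=k\begin{pmatrix}t&-t^2\\1&-t\end{pmatrix}$$

is nilpotent for every $t$, yet $w=y_1-ty_2$ satisfies $w''=-kw$.

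### New results

Write $D(a,r)$ for a closed disc and $D_r=D(0,r)$. Norms are Euclidean or operator norms, and $\|\cdot\|_F$ is the Frobenius norm. Assume $d,K\ge2$ and put

$$L=d+\log_2K.$$

The letter $C$ denotes absolute constants, which may change between occurrences. Our only hypothesis is

$$A\text{ is holomorphic on }D_9\text{ and }\|A\|\le K\text{ there.}\tag{H}$$

Coefficients analytic in a $\sigma$-neighbourhood of $[0,1]$ reduce to this case after cutting the interval into $O(1+1/\sigma)$ pieces.

**Theorem 1.** *Under (H), $[0,1]$ has a partition into at most $L^C$ intervals with the following property. For each interval $J$, with midpoint $t_J$, system (1) has a fundamental matrix $Ve^\Theta$ on $D(t_J,|J|)$. Here $V,\Theta$ are holomorphic, $\Theta$ is diagonal, and*

$$\|V\|,\ \|V^{-1}\|,\ \|\Theta\|\le\exp(L^C).$$

By Cauchy's estimates, polynomials of degree $L^C+\log_2(1/\varepsilon)$ approximate all three functions to within $\varepsilon$ on $J$.

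For the algorithm, $A$ is a matrix polynomial over $\mathbb Q(i)$, given by the list of all its coefficients in binary. We take $K$ to be a power of two satisfying (H), with $\log K$ polynomial in the input length.

**Theorem 2.** *There is a randomized algorithm which, given $A$ and a negative power of two $\varepsilon$, outputs a partition of $[0,1]$ into at most $L^C$ dyadic intervals. For each interval it also outputs matrix polynomials $V,\Theta$ over $\mathbb Q(i)$, with $\Theta$ diagonal, such that on that interval $Y=Ve^\Theta$ is invertible and*

$$\|Y'Y^{-1}-A\|\le\varepsilon.$$

*The output is always correct. The expected number of bit operations is polynomial in the input length and $\log(1/\varepsilon)$, with an exponent independent of $d$. For each fixed $d$, there is a deterministic polynomial-time algorithm.*

This also covers any $A$ satisfying (H) whose Taylor coefficients are available to the required precision: first truncate $A$ at degree $O(\log(K/\varepsilon))$ and round.

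Let $\Phi(t,s)$ be the propagator of (1).

**Corollary 3.** *Let $A$ be as in Theorem 2, let $t\in[0,1]$ be rational, and let an integer $M\ge1$ be given. The following tasks take expected time polynomial in the input length, $\log M$ and $\log(1/\delta)$.*

**(a)** *Suppose that some positive function $w$, not necessarily known, satisfies $w(0)=1$ and $\|\Phi(s',s)\|\le Mw(s')/w(s)$ for $0\le s\le s'\le1$. Compute $\Phi(t,0)$ in floating-point form with error at most $\delta w(t)$.*

**(b)** *Let $B_0,B_1,b$ have entries in $\mathbb Q(i)$. Suppose that every piecewise $C^1$ function $u$ satisfies*

$$\sup|u|\le M\Big(|B_0u(0)+B_1u(1)|+\int_0^1|u'-Au|+\sum|\text{jumps of }u|\Big).$$

*Compute $y(t)$ to within $\delta$, where $y$ solves (1) with $B_0y(0)+B_1y(1)=b\in\mathbb C^d$.*

For example, take $w=M=1$ in (a). The Schrödinger equation $i\psi'=TH(t)\psi$, with $H$ a Hermitian matrix polynomial, can then be solved in expected time polynomial in the size of $H$, $\log T$ and $\log(1/\delta)$. No gap assumption is needed. The same holds for time-dependent Markov and Lindblad generators, with $M\le d$. This complements quantum algorithms for slow analytic Hamiltonians [10], which address very large dimension.

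These are complexity results. We have not optimized the exponents and make no claim about practical speed.

### Method

We start from the idea of Domínguez, Graham and Kim [11] for the integral $\int fe^{ikg}$. They treat stationary points as singularities of a nonoscillatory amplitude and grade a mesh towards them. Away from these points they handle the oscillation exactly and approximate only slowly varying functions. On the tiny remaining cells, a crude rule suffices.

For (1), neither the phases nor the bad points are given. We obtain the bad points from a scalar equation attached to

$$X'=[A,X],\tag{2}$$

the equation for Lewis–Riesenfeld invariants [12]. The main step, Proposition 7, shows that away from these points (2) has a slowly varying solution with distinct eigenvalues. Its proof uses a cyclic vector (compare Katz [13]), a small-gain estimate (compare Zames [14]), and an exterior-power argument in the spirit of the avalanche principle [15]. Since (2) is linear, slowly varying solutions can be found by linear algebra, as in Levin's quadrature [16].

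## 2. Three elementary lemmas

Call a quantity *moderate* if its norm is at most $\exp(L^C)$. Sums and products of $L^C$ moderate quantities are moderate. The constant in a conclusion depends only on the constants in the hypotheses. Throughout, $n=d^2$. For a finite set $Z$, put

$$\rho_Z(z)=\min\{1,\operatorname{dist}(z,Z)\}.$$

**Lemma 4.** *Let $f$ be holomorphic and moderate on $D_8$, with $1/f(0)$ moderate. Let $Z$ be its zero set in $D_3$. Then $\#Z\le L^C$. If $z_0\in D_1$ and $\rho_Z(z_0)\ge1/K$, then $1/f$ is moderate on $D(z_0,\rho_Z(z_0)/2)$.*

*Proof.* Suppose $|f|\le e^b$ and $|f(0)|\ge e^{-b}$. By Jensen's formula, the number $k$ of zeros $a_j\in D_3$, counted with multiplicity, satisfies $k\log(8/3)\le2b$.

The function $g=f/\prod(z-a_j)$ satisfies $|g|\le e^b$ by the maximum principle, and $|g(0)|\ge e^{-b}3^{-k}$. Harnack's inequality for $b-\log|g|$ on $D_3$ gives $|g|\ge e^{-Cb}$ on $D_2$. On the stated disc, therefore, $|f|\ge e^{-Cb}(2K)^{-k}$. ∎

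**Lemma 5 (graded meshes).** *Let $0<\kappa\le1$. Bisect $[0,1]$ or $[-1,1]$ recursively. Suppose a cell with centre $t$ and half-length $h$ is bisected only if $h>\kappa\max\{\rho_Z(t),1/K\}$. Then at most $C(1+\#Z)\kappa^{-1}\log(2K/\kappa)$ cells are generated.*

*Proof.* Bisection occurs on at most $\log_2(2K/\kappa)$ levels. A level with $h>\kappa$ has at most $1/\kappa$ cells. On a level with $h\le\kappa$, each bisected cell has its centre within $h/\kappa$ of $Z$. There are at most $(1+1/\kappa)\#Z$ such cells. ∎

**Lemma 6.** *Let a polynomial $g$ of degree less than $k$ have a coefficient of modulus at least $a$. Then fewer than $k$ integers $j\in\{1,\dots,S\}$ satisfy $|g(j)|<a/(k(S+1)^k)$.*

*Proof.* Otherwise interpolate at $k$ such integers. The Lagrange basis polynomials have coefficients of modulus at most $(S+1)^k$. Every coefficient of $g$ would then have modulus less than $a$. ∎

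## 3. Bounded invariants

Solutions of (2) have the form $\Phi X_0\Phi^{-1}$, so their eigenvalues are constant. On complex discs they can grow exponentially in $K$. We show that some do not.

**Proposition 7.** *There is an absolute constant $c$ with the following property. Under (H), there is a set $Z$ of at most $L^c$ points such that, for every $z_0\in D_1$, equation (2) has a solution with eigenvalues $1,\dots,d$ satisfying*

$$\|X\|_F\le\exp(L^c)\quad\text{on }D(z_0,r(z_0)),\qquad r(z_0)=L^{-c}\max\{\rho_Z(z_0),1/K\}.$$

*Proof.* Identify matrices with $\mathbb C^n$ using the Frobenius norm. Write (2) as $x'=\mathcal Ax$, where $\|\mathcal A\|\le2K$. Its propagator is

$$\Psi(z,w):X\mapsto\Phi(z,w)X\Phi(z,w)^{-1}.$$

**Step 1: a scalar equation and the set $Z$.** Let $\omega=e^{2\pi i/n}$. Let $c_0(z)$ be the Taylor polynomial of degree $n$ at $0$ of the row vector

$$(e^{\omega z},e^{\omega^2z},\dots,e^{\omega^nz})\,\Psi(0,z),$$

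and put $c_{k+1}=c_k'+c_k\mathcal A$. Since $\|\Psi(0,z)\|\le e$ for $|z|\le1/(2K)$, Cauchy's estimates show that $c_0$ is moderate on $D_9$. Each step of the recursion costs a factor at most $n+2K$ if the radius is reduced by $1/n$. Thus $c_0,\dots,c_n$ are moderate on $D_8$.

If $x'=\mathcal Ax$ and $u=c_0x$, then $u^{(k)}=c_kx$. By the choice of $c_0$, it follows that $c_k(0)=(\omega^{jk})_{j=1}^n$ for $k\le n$.

Let $W$ have rows $c_0,\dots,c_{n-1}$. Let

$$p(z,\xi)=\sum_{k=0}^n b_k(z)\xi^k$$

be the determinant with rows $(c_k(z),\xi^k)$, $0\le k\le n$. Cofactor expansion gives $b_n=\det W$ and $\sum b_kc_k=0$. Hence

$$\sum_{k=0}^nb_ku^{(k)}=0,\qquad (u,u',\dots,u^{(n-1)})^T=Wx.$$

Moreover $p(0,\xi)=\det W(0)\,(\xi^n-1)$ and $|\det W(0)|=n^{n/2}$.

By Sylvester's formula, the discriminant of $p$ in $\xi$ is a polynomial of degree $2n-2$ in the $b_k$, and the sum of the moduli of its coefficients is moderate. So

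$$f=b_0\,b_n\operatorname{Disc}_\xi p$$

is moderate on $D_8$, and $|f(0)|\ge1$. Let $Z$ be its zero set in $D_3$. Lemma 4 bounds $\#Z$.

Fix $z_0$ and put $\rho=\rho_Z(z_0)$. If $\rho<1/K$, take $X(z_0)=\operatorname{diag}(1,\dots,d)$. This works because $\|\Phi(z,z_0)^{\pm1}\|\le e$ on $D(z_0,1/K)$. From now on assume $\rho\ge1/K$.

**Step 2: freezing the coefficients.** On $D(z_0,\rho/2)$, Lemma 4 shows that each of the three factors of $f$ has a moderate reciprocal. The roots $\nu_j(z)$ of $p(z,\cdot)$ are therefore holomorphic there, and

$$\nu_j^{\pm1},\qquad(\nu_i-\nu_j)^{-1}\ \ (i\ne j),\qquad W^{\pm1}$$

are moderate. Put $\lambda_j=\nu_j(z_0)$. Apply the Borel–Carathéodory inequality to $\log(\nu_j/\lambda_j)$, whose real part is at most $L^C$. It gives a radius $R$ with $L^{-C}\rho\le R\le\rho/8$ such that

$$|\nu_j(z)-\lambda_j|\le\frac{|\lambda_j|}{100n^2}\qquad\text{on }D(z_0,2R).$$

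Choose a unit complex number $\theta$ with $|\operatorname{Re}(\theta\lambda_j)|\ge|\lambda_j|/(2n)$ for all $j$. This is possible because each $j$ excludes arcs of total length at most $\pi/n$.

Call a unit number $\vartheta$ *admissible* if $|\vartheta-\theta|\le1/(4n)$. Then $|\operatorname{Re}(\vartheta\lambda_j)|\ge|\lambda_j|/(4n)$, and the sign of this real part does not depend on $\vartheta$. These signs split the indices into classes $+$ and $-$, either of which may be empty.

Put $\zeta=(z-z_0)/(2R)$ and expand

$$P(z,\xi):=\prod_j(\xi-\nu_j(z))=P_0(\xi)+\sum_{l\ge1}\zeta^lP_l(\xi).$$

For $l\ge1$ we have $\deg P_l<n$. With $q_j=P_0/(\xi-\lambda_j)$, write

$$P_l=\sum_j\alpha_{lj}q_j,\qquad\alpha_{lj}=P_l(\lambda_j)/q_j(\lambda_j).$$

Cauchy's estimates show that $\alpha=\sup_{l,j}|\alpha_{lj}|$ is moderate.

If $\vartheta$ is admissible and $\vartheta\xi\in i\mathbb R$, then $|\xi-\lambda_j|\ge|\lambda_j|/(4n)$. Hence for $|\zeta|\le1$,

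$$\left|\frac{P(z,\xi)}{P_0(\xi)}-1\right|\le\Big(1+\frac1{25n}\Big)^n-1\le\frac14.$$

Cauchy's estimates in $\zeta$ now give

$$\Big|\sum_j\frac{\alpha_{lj}}{\xi-\lambda_j}\Big|=\Big|\frac{P_l(\xi)}{P_0(\xi)}\Big|\le\frac14\qquad(l\ge1,\ \vartheta\xi\in i\mathbb R).\tag{3}$$

Introduce coordinates $y_j=q_j(d/dz)u$. Then $y=TWx$, where the constant matrix $T$ and its inverse are moderate. Indeed, $T$ times the Vandermonde matrix of the $\lambda_j$ is $\operatorname{diag}(q_j(\lambda_j))$. In these coordinates the equation is

$$y_j'=\lambda_jy_j+g,\qquad g=-\sum_{l\ge1}\zeta^l\sum_i\alpha_{li}y_i.\tag{4}$$

**Step 3: a boundary value estimate.** Call a segment $z=w+\vartheta s$, $0\le s\le\ell$, admissible if it lies in $D(z_0,R)$ and $\vartheta$ is admissible. On such a segment, $\ell\le1$ and $|\zeta|\le1/2$.

Let $y$ solve (4) along the segment, except possibly for one interior jump $J\in\mathbb C^n$. We claim that

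$$\sup_s|y(s)|\le\exp(L^C)\,\big|(y_+(\ell),\,y_-(0),\,J)\big|.\tag{5}$$

Let $a$ be the norm on the right. Extend $g$ by zero to $s\in\mathbb R$, and define

$$\tilde y_j(s)=\begin{cases}-\vartheta\int_s^\infty e^{\vartheta\lambda_j(s-\sigma)}g(\sigma)\,d\sigma,&j\text{ in class }+,\\[4pt] \phantom{-}\vartheta\int_{-\infty}^s e^{\vartheta\lambda_j(s-\sigma)}g(\sigma)\,d\sigma,&j\text{ in class }-.\end{cases}$$

Then $|\tilde y_j|\le\|g\|_{L^1}\le\|g\|_{L^2}$. The Fourier transform of $\tilde y_j$ is $\hat g(\tau)/(i\tau/\vartheta-\lambda_j)$. Thus (3) and Plancherel's theorem give

$$\Big\|\sum_j\alpha_{lj}\tilde y_j\Big\|_{L^2}\le\tfrac14\|g\|_{L^2}.$$

On $[0,\ell]$, the difference $h_j=y_j-\tilde y_j$ solves $dh_j/ds=\vartheta\lambda_jh_j$, apart from the jump $J_j$. In class $+$ it equals $y_j(\ell)$ at $s=\ell$ and decays backwards. In class $-$ it equals $y_j(0)$ at $s=0$ and decays forwards. Hence $|h_j|\le2a$.

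Substituting $y=\tilde y+h$ in the formula for $g$ gives

$$\|g\|_{L^2}\le\tfrac14\|g\|_{L^2}+2n\alpha a.$$

This bounds $g$, hence $\tilde y$, and proves (5).

**Step 4: singular values.** For an invertible $n\times n$ matrix $G$ with singular values $\sigma_i$, put

$$F(G)=\sum_i\log^+\sigma_i=\max_{0\le k\le n}\log\|\wedge^kG\|.$$

Then $F(G_2G_1)\le F(G_2)+F(G_1)$. Write $a\approx b$ for $|a-b|\le L^C$.

For a linear map $\Gamma$ on $\mathbb C^k$, let $\operatorname{vol}\Gamma=\det(\Gamma^*\Gamma)^{1/2}$. We use two elementary facts:

- If $|\Gamma_1v|\le a|\Gamma_2v|$ for all $v$, then $\operatorname{vol}\Gamma_1\le a^k\operatorname{vol}\Gamma_2$.
- The map $v\mapsto(v,Gv)$ has volume $\prod(1+\sigma_i^2)^{1/2}$, whose logarithm is $\approx F(G)$.

Let $G=G(z,w)$ be the propagator of (4) along an admissible segment from $w$ to $z$. Since $(TW)^{\pm1}$ are moderate, $F(G)\approx F(\Psi(z,w))$.

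By (5) with $J=0$, the vectors $(v,Gv)$ and $((Gv)_+,v_-)$ have the same norm up to a moderate factor. The map $v\mapsto((Gv)_+,v_-)$ has determinant $\det G_{++}$, where an empty determinant is $1$. Therefore $\det G_{++}\ne0$ and

$$F(\Psi(z,w))\approx\log|\det G_{++}(z,w)|.\tag{6}$$

Now cut the segment into two pieces, with propagators $G_1,G_2$. Start solutions on the two pieces at arbitrary vectors $v_1,v_2$. By (5),

$$|(v_1,G_1v_1,v_2,G_2v_2)|\le\exp(L^C)\,\big|((G_2v_2)_+,\,(v_1)_-,\,v_2-G_1v_1)\big|.$$

In the variables $v_1$ and $v_2-G_1v_1$, the map on the right is block triangular with determinant $\det(G_2G_1)_{++}$. Comparing volumes and using (6), we obtain

$$F(G_1)+F(G_2)\le F(G_2G_1)+L^C.\tag{7}$$

**Step 5: from a segment to a disc.** Put $z_\pm=z_0\pm R\theta$ and $r_0=R/(100n)$. Define

$$\Delta(z)=F(\Psi(z_+,z))+F(\Psi(z,z_-))-F(\Psi(z_+,z_-))\ge0.$$

By (7), $\Delta(z_0)\le L^C$.

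For $z\in D(z_0,2r_0)$, the segments from $z_-$ to $z$ and from $z$ to $z_+$ are admissible. By (6), on this disc $\Delta$ differs by at most $L^C$ from the harmonic function

$$\log|\det G_{++}(z_+,z)\det G_{++}(z,z_-)|-F(\Psi(z_+,z_-)).$$

Adding $L^C$ makes this function nonnegative. Harnack's inequality therefore gives

$$\Delta(z)\le L^C\qquad\text{on }D(z_0,r_0).\tag{8}$$

**Step 6: bounded projections.** Let a $d\times d$ matrix $\Phi$ have singular values $\sigma_1\ge\dots\ge\sigma_d>0$. Conjugation by $\Phi$ has singular values $\sigma_i/\sigma_j$. Its value of $F$ is therefore

$$\sum_{i<j}\log\frac{\sigma_i}{\sigma_j}=\sum_{k=1}^{d-1}\log\frac{\|\wedge^k\Phi\|^2}{|\det\Phi|}.$$

Put $\Phi_1=\Phi(z,z_-)$ and $\Phi_2=\Phi(z_+,z)$. The determinants cancel in $\Delta$, leaving

$$\Delta(z)=2\sum_{k=1}^{d-1}\log\frac{\|\wedge^k\Phi_2\|\,\|\wedge^k\Phi_1\|}{\|\wedge^k(\Phi_2\Phi_1)\|}.$$

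Each ratio is at least $1$. By (8), each is moderate on $D(z_0,r_0)$.

Take a singular value decomposition $\Phi_2\Phi_1=\Phi(z_+,z_-)=\sum_i\sigma_iu_iv_i^*$, with the $\sigma_i$ decreasing. It does not depend on $z$. Define

$$X_k(z)=\Phi_1\Big(\sum_{i\le k}v_iv_i^*\Big)\Phi_1^{-1}=\Phi_1\Big(\sum_{i\le k}\sigma_i^{-1}v_iu_i^*\Big)\Phi_2.$$

This is a solution of (2) and a projection of rank $k$. It fixes a $k$-dimensional subspace pointwise, so its $k$ nonzero singular values are at least $1$. Consequently

$$\|X_k\|\le\|\wedge^kX_k\|\le\frac{\|\wedge^k\Phi_1\|\,\|\wedge^k\Phi_2\|}{\sigma_1\cdots\sigma_k}.$$

For $k<d$ this is one of the ratios above, and $X_d=I$. So $X=X_1+\dots+X_d$ is moderate on $D(z_0,r_0)$ and has eigenvalues $1,\dots,d$. Since $r_0\ge L^{-C}\rho$, the proposition follows. ∎

## 4. From invariants to phase functions

Write $\operatorname{disc}X$ for the discriminant of the characteristic polynomial $\chi_X$. The next lemma applies to both exact and approximate invariants.

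**Lemma 8.** *Let $B$ satisfy (H). Let $X$ be holomorphic and moderate on $D_9$, with $1/\operatorname{disc}X(0)$ moderate. Let $0\le\eta\le\exp(-L^C)$, with $C$ sufficiently large. Suppose that $\|X'-[B,X]\|\le\eta$ on $D_9$, and that $|\mu_j-\lambda_j|\le\eta$, where $\lambda_1,\dots,\lambda_d$ are the eigenvalues of $X(0)$.*

*Let $V(s)$ have columns*

$$\prod_{i\ne j}(X(s)-\mu_i)\,v\quad(1\le j\le d),\qquad v=(1,\tau,\dots,\tau^{d-1})^T,$$

*where $\tau\in\{1,\dots,n\}$ maximizes $|\det V(0)|$. Let $Z'$ be the zero set of $\det V$ in $D_3$, and put $N=V^{-1}(BV-V')$.*

*Then $\#Z'\le L^C$. If $s_0\in D_1$ and $\rho_{Z'}(s_0)\ge1/K$, then on $D(s_0,\rho_{Z'}(s_0)/2)$ the matrices $V^{\pm1}$ and $N$ are moderate, and*

$$\|N-\operatorname{diag}N\|\le\eta\exp(L^C).$$

*Proof.* Clearly $V$ is moderate on $D_9$, so $V'$ is moderate on $D_8$. The reciprocals of the differences $\lambda_i-\lambda_j$ are moderate. Since $\eta$ is small, the same holds for $\mu_i-\mu_j$.

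Let the rows $u_k$ of $U$ be unit left eigenvectors of $X(0)$. Then $|\det U|\le1$, and

$$(UV(0))_{kj}=(u_kv)\prod_{i\ne j}(\lambda_k-\mu_i).$$

Cauchy's determinant formula, with denominators cleared, gives

$$|\det V(0)|\ge\prod_k|u_kv|\prod_{i<j}|\lambda_i-\lambda_j|\,|\mu_i-\mu_j|.$$

Each $u_kv$ is a polynomial in $\tau$ of degree less than $d$, with a coefficient of modulus at least $d^{-1/2}$. Lemma 6 excludes at most $d(d-1)<n$ values of $\tau$ in total. For any other value, all $1/(u_kv)$ are moderate. Thus $1/\det V(0)$ is moderate, and Lemma 4 gives every assertion but the last.

Put $\mathcal R=X'-[B,X]$. The coefficients of $\chi_X$ are invariant under conjugation, so their differentials vanish in the direction $[B,X]$. Their derivatives in $s$ are therefore at most $\eta\exp(L^C)$. Hence $\chi_{X(s)}$ and $\tilde\chi(x)=\prod(x-\mu_i)$ differ coefficientwise by at most $\eta\exp(L^C)$ on $D_9$.

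Let $\mu=\operatorname{diag}(\mu_j)$ and $\Xi=XV-V\mu$. Each column of $\Xi$ equals $\tilde\chi(X)v$. By Cayley–Hamilton and Cauchy's estimates, $\Xi$ and $\Xi'$ have norm at most $\eta\exp(L^C)$ on $D_8$.

Differentiating the definition of $\Xi$ and using $VN=BV-V'$ gives

$$XVN-VN\mu=\mathcal RV+B\Xi-\Xi'.$$

Since $XV=V\mu+\Xi$, this says

$$[\mu,N]=V^{-1}(\mathcal RV+B\Xi-\Xi'-\Xi N).$$

The $(i,j)$ entry on the left is $(\mu_i-\mu_j)N_{ij}$, which proves the last assertion. ∎

**Proof of Theorem 1.** Call a cell of $[0,1]$ with centre $t$ and half-length $h$ *good* if $20h\le r(t)$, with $r$ as in Proposition 7. By Lemma 5, bisection produces a partition into at most $L^C$ good cells.

On each good cell put $B(s)=hA(t+hs)$, which satisfies (H). Apply Lemma 8 to the rescaled invariant from Proposition 7, with $\eta=0$. The resulting matrix $N$ is diagonal.

Next bisect $[-1,1]$ until each subcell, with centre $s_0$ and half-length $\ell$, satisfies

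$$\ell\le\tfrac14\max\{\rho_{Z'}(s_0),1/K\}.\tag{9}$$

Lemma 5 again gives at most $L^C$ subcells.

If $\rho_{Z'}(s_0)\ge1/K$, put $\Theta=\int_{s_0}^sN$. Then $(Ve^\Theta)'=BVe^\Theta$, and Lemma 8 gives the required bounds on $D(s_0,2\ell)$.

Otherwise $2\ell\le1/K$. Take $\Theta=0$ and replace $V$ by the propagator of $B$ from $s_0$. On $D(s_0,2\ell)$ it and its inverse have norm at most $e$. ∎

## 5. The algorithm: proof of Theorem 2

We use the following standard polynomial-time operations over $\mathbb Q(i)$:

- exact linear algebra, including determinants of univariate polynomial matrices;
- deciding whether a real univariate polynomial is positive on a rational interval [17];
- approximating all roots of a polynomial to within $\eta$, in time polynomial in its size and $\log(1/\eta)$ [18].

Set

$$\eta=\varepsilon\,2^{-L^{C_1}},\qquad m=C_2\log_2(1/\eta),$$

where $C_1,C_2$ are sufficiently large absolute integers. Every moderate bound below is independent of $\eta$ and $m$, so these two constants may be chosen last. The algorithm never computes $Z$ or $Z'$.

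### Stage 1: finding approximate invariants

Consider a dyadic cell with centre $t$ and half-length $h$, and put $B(s)=hA(t+hs)$. For a matrix polynomial $X=\sum_kX^{[k]}s^k$, define

$$\|X\|_*^2=\sum_k100^k\|X^{[k]}\|_F^2.$$

This is the mean of $\|X\|_F^2$ on $|s|=10$. Cauchy–Schwarz gives $\sup_{D_9}\|X\|_F\le3\|X\|_*$.

Fix a moderate integer $\beta\ge2\exp(L^c)$. On matrix polynomials of degree at most $m$, consider the positive definite Hermitian form

$$Q(X)=\beta^{-2}\|X\|_*^2+(12n^3/\eta)^2\,\|X'-[B,X]\|_*^2.$$

The $Q$-orthogonal complement of $\{X:X(0)=0\}$ has dimension $n$. Compute an orthogonal basis $U_1,\dots,U_n$ of it, scaled by powers of two so that $1\le Q(U_i)\le4$.

A *trial* chooses $x$ uniformly from $\{1,\dots,2n^2\}^n$ and forms $X=\sum x_iU_i$. It *succeeds* if

$$|\operatorname{disc}X(0)|\ge\gamma:=\big(n^2(2n^2+1)^n\big)^{-n}.$$

Every trial has $Q(X)\le16n^5$. Hence on $D_9$,

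$$\|X\|\le12n^3\beta,\qquad\|X'-[B,X]\|\le\eta.$$

Since $1/\gamma$ is moderate, a successful trial on any cell supplies an $X$ satisfying the hypotheses of Lemma 8.

**Claim.** *On a good cell, a trial succeeds with probability at least $1/2$.*

*Proof.* The rescaled invariant of Proposition 7 has Frobenius norm at most $\beta/2$ on $D_{20}$, and $\|B\|\le K$ there. Let $\hat X$ be its Taylor polynomial of degree $m$. On $D_{10}$, Cauchy's estimates and our choice of parameters give

$$\|\hat X\|_F\le\beta,\qquad\|\hat X'-[B,\hat X]\|_F\le\beta(m+2+K)2^{-m}\le\frac{\eta}{12n^3}.$$

Thus $Q(\hat X)\le2$. The orthogonal projection $\sum a_iU_i$ of $\hat X$ has the same value at $0$, and $\sum|a_i|\le\sqrt{2n}\le n$.

The polynomial $\varphi(x)=\operatorname{disc}\big(\sum x_iU_i(0)\big)$ is homogeneous of degree $d(d-1)<n$. It satisfies $\varphi(a)=\prod_{i<j}(i-j)^2\ge1$, so it has a coefficient of modulus at least $n^{-n}$.

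Substitute the random variables one at a time, as in the Schwartz–Zippel lemma. At each step, apply Lemma 6, with $k=n$ and $S=2n^2$, to the univariate coefficient polynomial that contains a largest coefficient. Except with probability $1/(2n)$, the largest coefficient modulus falls by a factor of at most $n(2n^2+1)^n$. After $n$ steps, $|\varphi(x)|\ge\gamma$ with probability at least $1/2$. ∎

Let the integer $T_0\le L^C$ be the bound from Lemma 5 on the number of cells generated when no good cell is bisected. Start from $[0,1]$ and make $\lceil\log_2(2T_0)\rceil$ trials on each cell. Accept the cell if a trial succeeds, and otherwise bisect it. Restart if more than $T_0$ cells are generated.

In one run, the probability of bisecting a good cell is at most $1/2$. The expected number of runs is therefore at most two. Every accepted cell has $h\ge2^{-T_0}$, so $1/h$ is moderate.

For fixed $d$, trying all choices of $x$ makes this stage deterministic.

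### Stage 2: extracting the phases

On each accepted cell, compute the $\mu_j$ and the polynomial $V$ of Lemma 8. Process subcells of $[-1,1]$ recursively. Let the current subcell have centre $s_0$ and half-length $\ell$.

1. If $\ell\le1/(4K)$, output the degree-$m$ Taylor polynomial of the propagator of $B$ from $s_0$, together with $\Theta=0$.
2. Otherwise, if $\det V(s_0)\ne0$, let $\Theta'$ be the degree-$m$ Taylor polynomial of $\operatorname{diag}N$ at $s_0$, with $\Theta(s_0)=0$. Test whether
$$\|(V'+V\Theta'-BV)\operatorname{adj}V\|_F^2<(\varepsilon h)^2|\det V|^2\tag{10}$$
throughout the subcell. If so, output $(V,\Theta)$.
3. If nothing was output, bisect the subcell.

*Correctness.* In case 1, the propagator and its inverse have norm at most $e$ on $D(s_0,1/K)$. By Cauchy's estimates, its truncation $Y$ is invertible on the subcell and

$$\|Y'Y^{-1}-B\|\le CK2^{-m}\le\varepsilon h.$$

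In case 2, inequality (10) implies that $V$ is invertible and that $Y=Ve^\Theta$ satisfies $\|Y'Y^{-1}-B\|\le\varepsilon h$. Returning to the original variable divides these errors by $h$.

*Number of subcells.* Suppose that (9) holds and case 1 does not apply. Then $\rho_{Z'}(s_0)>1/K$ and $\ell\le\rho_{Z'}(s_0)/4$. Lemma 8 and Cauchy's estimates give

$$\|Y'Y^{-1}-B\|_F=\|V(\Theta'-N)V^{-1}\|_F\le(\eta+2^{-m})\exp(L^C)<\varepsilon h.$$

So (10) holds. A subcell satisfying (9) is therefore never bisected, and Lemma 5 bounds the number of subcells by $L^C$.

*Bit complexity.* All endpoints have at most $L^C$ bits. Stage 1 uses linear algebra in dimension $n(m+1)$ on numbers of polynomial size. Stage 2 uses root approximation, arithmetic with univariate matrix polynomials, and the positivity test (10).

It also needs $m+1$ Taylor coefficients of a rational function or of a propagator. These have polynomial bit size by their linear recurrences: the denominators divide $m!$ times an $O(m)$-th power of an integer of polynomial bit size. Thus each cell costs polynomial time, and Theorem 2 follows. ∎

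## 6. Forward errors: proof of Corollary 3

Apply Theorem 2 with $\varepsilon\le1/(2M)$. It gives exact local fundamental matrices for $A+E$, where $E$ is piecewise continuous and $\|E\|\le\varepsilon$. Insert $t$ as a mesh point.

At the endpoints of each cell, $V$ is an invertible matrix over $\mathbb Q(i)$ of polynomial bit size. Hence $\log\|V^{\pm1}\|$ is polynomially bounded there. The exponential of an element of $\mathbb Q(i)$ can be computed in floating-point form, to prescribed relative accuracy, in polynomial time by argument reduction.

**(a)** Let $\tilde\Phi$ be the propagator of $A+E$. The weights telescope in the Dyson series, so

$$\|\tilde\Phi(s',s)-\Phi(s',s)\|\le M(e^{M\varepsilon}-1)\frac{w(s')}{w(s)}\le2M^2\varepsilon\,\frac{w(s')}{w(s)}.$$

The matrix $\tilde\Phi(t,0)$ is a product of $k\le L^C$ factors

$$V(s')e^{\Theta(s')-\Theta(s)}V(s)^{-1},$$

each of norm at most $2Mw(s')/w(s)$. By the bounds on $V^{\pm1}$, each factor can be computed with relative error $\epsilon_1$ in norm using polynomially many extra bits. To do so, first factor out a power of two close to the largest exponential.

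The error in the product is then at most $((1+\epsilon_1)^k-1)(2M)^kw(t)$. It suffices to choose $\varepsilon\le\delta/(4M^2)$ and $\epsilon_1\le\delta/(4k(2M)^k)$, where we may assume $\delta\le1$.

**(b)** The stability inequality holds for $A+E$ with constant $2M$. The perturbed problem therefore has a unique solution $\tilde y$, and

$$\sup|\tilde y-y|\le M\varepsilon\sup|\tilde y|\le2M^2\varepsilon|b|.$$

Choose $\varepsilon$ so that this is at most $\delta/2$.

On each cell write $\tilde y=Ve^{\Theta-\Theta^0}a$. Here $\Theta^0$ is constant and diagonal, and its $j$th entry is the larger endpoint value of $\operatorname{Re}\Theta_{jj}$. Continuity and the boundary condition form a square linear system for the vectors $a$.

All exponentials in this system have modulus at most $1$, so the logarithm of its norm is polynomially bounded. The same holds for its inverse. Indeed, for any piecewise solution $u$ of this form, the normalization gives

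$$|a_j|\le\max_{\text{endpoints}}\|V^{-1}\|\,\sup|u|,$$

and stability bounds $\sup|u|$ by $2M$ times the sum of the boundary and jump data. Computing the entries to polynomially many bits and solving the resulting rational system therefore gives $\tilde y(t)$ to within $\delta/2$. ∎

Randomness is used only to choose a matrix with separated eigenvalues in Stage 1. We leave open whether it can be removed while keeping the running time polynomial in $d$.
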